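# Approximating minimum k-cut within 2 − Ω(log log k / √log k)

Claude

*Autonomous unpublished manuscript*

**Abstract.** The greedy splitting algorithm of Xiao, Cai and Yao approximates minimum $k$-cut within about $2-h/k$ in time $n^{O(h)}$. In polynomial time this gives $2-O(1/k)$. We give a deterministic polynomial-time splitting algorithm with ratio $2-\Omega(\log\log k/\sqrt{\log k})$ on all weighted graphs. We also obtain ratio $2-\varepsilon$, for every small fixed $\varepsilon>0$, in time $2^{O(k^{O(\varepsilon/\log(1/\varepsilon))})}$ times a polynomial in the input size.

## 1. Introduction

Let $G=(V,E,w)$ be a connected loopless graph with $n$ vertices and positive rational edge weights, and let $2\le k\le n$. A *$k$-cut* is an edge set whose removal leaves at least $k$ components. Write $\mathrm{OPT}$ for the minimum weight of a $k$-cut. Throughout, "poly" denotes a fixed polynomial in the input length.

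### Previous results

Saran and Vazirani [SV] obtained ratio $2-2/k$. Following Kapoor and Zhao–Nagamochi–Ibaraki, Xiao, Cai and Yao [XCY] analysed the algorithm that successively removes minimum $h_i$-way splits, where $h_1\le\dots\le h_q$ and $\sum_i(h_i-1)=k-1$. They proved that its ratio is exactly
$$2-\sum_i\binom{h_i}{2}\Big/\binom k2\ \ \ge\ 2-\frac{h_q}{k}.$$
Its running time is $n^{O(h_q)}$. To my knowledge, $2-O(1/k)$ has remained the best polynomial-time ratio for general graphs as a function of $k$. Under the Small Set Expansion Hypothesis, every constant ratio below 2 is NP-hard (Manurangsi [M]). The remaining question is therefore how slowly the ratio can tend to 2.

Constant ratios below 2 are known in time superexponential in $k$:

| Ratio | Time | Source |
|---|---|---|
| $1.9997$ | $2^{O(k^6)}\,\mathrm{poly}$ | Gupta–Lee–Li [GLL1] |
| $1.81$ | $2^{O(k^2)}\,\mathrm{poly}$ | Gupta–Lee–Li [GLL2] |
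| $5/3+\varepsilon$ | $2^{O(k^2\log k)}\,\mathrm{poly}$ | Kawarabayashi–Lin [KL] |
| $1+\varepsilon$ | $(k/\varepsilon)^{O(k)}\,\mathrm{poly}$ | Lokshtanov–Saurabh–Surianarayanan [LSS] |

For fixed $k$ the problem can be solved exactly in polynomial time [GH]. Vaughn [V] recently achieved time $k^{O(k^2)}n^{k-1}\log^{O(1)}n$.

### New results

**Theorem 1.** There are an absolute constant $c>0$ and a deterministic polynomial-time algorithm that, given $G$ and $k\ge3$, returns a $k$-cut of weight at most
$$\Big(2-c\,\frac{\ln\ln k}{\sqrt{\ln k}}\Big)\mathrm{OPT}.$$

The algorithm of [XCY] needs $h_q=k^{1-o(1)}$ to match this ratio.

**Theorem 2.** There are absolute constants $\varepsilon_0,c'>0$ such that, for $0<\varepsilon\le\varepsilon_0$, a $k$-cut of weight at most $(2-\varepsilon)\mathrm{OPT}$ can be found deterministically in time
$$2^{O\left(\varepsilon^{-1/2}+k^{c'\varepsilon/\ln(1/\varepsilon)}\right)}\cdot\mathrm{poly}.$$

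In particular, for every $\eta>0$ some constant ratio below 2 is achievable in time $2^{O(k^\eta)}\mathrm{poly}$. The constants in both theorems are poor, and the improvements are asymptotic.

### Method and credit

We first reduce $k$-cut to a small-set expansion problem, losing only a constant factor in the error parameter. The reduction starts from the Lagrangian approach of Narayanan–Roy–Patkar, Barahona, and Ravi–Sinha (see [RS]). It also uses the observation of [GLL1] that near-minimum cuts either form a laminar family or give a cheap split.

We then solve the expansion problem in two stages. A random walk either finds a solution or confines a sparse vector with Rayleigh quotient near 1 to an explicit, moderately small set. Inside that set we round a semidefinite program (Theorem 1) or enumerate a subspace (Theorem 2).

The walk arguments and subspace enumeration build on Arora–Barak–Steurer [ABS], Steurer [S], and the local algorithms of [KwL, OT]. The semidefinite program and the idea of its rounding come from Raghavendra–Steurer–Tetali [RST]. The main new steps are the reduction (Section 3) and the localization (Lemmas 8 and 9), which makes the loss in the rounding small.

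We use the following deterministic polynomial-time algorithms without proof:

- minimum $k$-cut for $k\le5$ [GH];
- listing all cuts of weight at most $1.1$ times the minimum [NNI];
- submodular minimization, and semidefinite optimization to a given additive error over a bounded region with a known relative interior point [GLS];
- finding a subgraph of maximum average weighted degree [G].

## 2. The dense set problem

Fix $\gamma$ such that $1/\gamma$ is an integer that is at least $10^4$. Put
$$\zeta=\gamma^5,\qquad \phi=\gamma^{10},\qquad \theta=\phi/200 .$$
For a matrix $A$ and an index set $S$, write $A(S)=\sum_{u,v\in S}A_{uv}$. Inequalities between matrices or vectors are entrywise.

**Dense set problem.** The input is an integer $s\ge3$ and symmetric rational matrices $0\le C\le A$ with zero diagonal, where $A$ has row sums at most 1. Put
$$t=2s,\qquad M=(1-\zeta)A+\zeta C.$$

- *Promise:* some nonempty $S$ has $|S|\le t$ and $M(S)\ge(1-\phi)|S|$.
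- *Goal:* find a nonempty $T$ with $|T|\le s$ and $C(T)\ge4\zeta|T|$.

A solver must meet its time bound on every input, but it may report failure if the promise is false.

**Proposition 3.** Minimum $k$-cut can be approximated within $2-\theta/(1+\theta)$ in polynomial time, using polynomially many calls to a dense set solver, each with $t\le k$.

**Proposition 4.** Let $\Lambda=1+\phi\ln t/\ln(1/\gamma)$. The dense set problem can be solved deterministically

(a) in time $2^{O(1/\zeta)}\mathrm{poly}$, if $\phi\sqrt{\ln t}\le\frac1{25}\ln(1/\gamma)$;

(b) in time $2^{O(1/\zeta)+e^{O(\Lambda)}}\mathrm{poly}$ in general.

**Proof of Theorem 1.** Let
$$\phi_*=\frac{\ln\ln k}{1000\sqrt{\ln k}},\qquad \frac1\gamma=\max\{10^4,\lceil\phi_*^{-1/10}\rceil\}.$$
Then $\phi\le\phi_*$ and $\phi=\Omega(\phi_*)$. Since $\ln y\le4y^{1/4}$, we have $1/\phi_*\ge(\ln k)^{1/4}$, and hence $\ln(1/\gamma)\ge\frac1{40}\ln\ln k$. For $t\le k$ this gives
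$$\phi\sqrt{\ln t}\le\tfrac1{1000}\ln\ln k\le\tfrac1{25}\ln(1/\gamma).$$
Also $1/\zeta=\phi^{-1/2}=O((\ln k)^{1/4})$. Apply Propositions 3 and 4(a). ∎

**Proof of Theorem 2.** Take $\varepsilon_0=10^{-43}$, and let $1/\gamma$ be the largest integer for which $\phi\ge400\varepsilon$. Then $1/\gamma\ge10^4$, $\phi=\Theta(\varepsilon)$ and $\theta/(1+\theta)\ge\varepsilon$. Apply Propositions 3 and 4(b). ∎

## 3. The reduction

A *split of order $j$* is an edge set whose removal increases the number of components by at least $j$. Its *price* is its weight divided by $j$. By restoring edges one at a time, we can always make the increase exactly $j$.

Write $\delta(X)$ for the set of edges leaving $X$, and put $d(X)=w(\delta(X))$. For disjoint sets $X,Y$, let $w(X,Y)$ be the weight of the edges between them. The weight of a partition is the weight of the edges joining different parts.

### 3.1 Finding one cheap split

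**Lemma 5.** Let $H$ be a connected graph with minimum cut 1, and let $s\ge3$. Suppose $H$ has a partition $S_1,\dots,S_q$ with $2\le q\le2s+1$ and
$$\sum_i d(S_i)\le(1+\theta)(q-1).$$
Given only $H$ and $s$, we can find a split of order at most $s$ and price at most $1-\theta$, in polynomial time with at most one call to the solver.

**Proof.** Put $x(X)=d(X)-1$, which is nonnegative for nonempty proper subsets $X$. The hypothesis implies
$$1+\sum_i x(S_i)\le\theta q. \tag{1}$$
Fix a vertex $v_0$. List the family $\mathcal L$ of all nonempty $X\subseteq V(H)\setminus\{v_0\}$ with $d(X)\le1.1$.

*Step 1: pairs of cuts.* Suppose $X,Y\in\mathcal L$ intersect and neither contains the other. Then $\delta(X)\cup\delta(Y)$ is a split of order 3 and price at most $2.2/3$, and we return it. So assume that $\mathcal L$ is laminar.

For any distinct $X,Y\in\mathcal L$, the set $\delta(X)\cup\delta(Y)$ is a split of order 2. If its price is at most $1-\theta$, we return it. So assume also that
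$$w(\delta(X)\cap\delta(Y))\le x(X)+x(Y)+2\theta\le\tfrac14
\qquad\text{for distinct }X,Y\in\mathcal L. \tag{2}$$

*Step 2: the instance.* The *parent* of $X\in\mathcal L$ is the smallest member of $\mathcal L\cup\{V(H)\}$ that strictly contains $X$. Distinct sets with the same parent are *siblings*; they are disjoint. Index $A$ by $\mathcal L$, and set
$$A_{XY}=\frac{w(X,Y)}{\max\{d(X),d(Y)\}}$$
for siblings $X,Y$, with all other entries zero. The row sums are at most 1. Call $X$ *cheap* if $x(X)\le\zeta$. Let $C_{XY}=A_{XY}$ if both sets are cheap, and $C_{XY}=0$ otherwise.

Suppose the solver returns $T$. Discard its non-cheap members and group the rest by parent. Some nonempty group $T'$ has $C(T')\ge4\zeta|T'|$. Its members are disjoint and avoid $v_0$. Therefore $\bigcup_{X\in T'}\delta(X)$ is a split of order $|T'|\le s$, and its weight is at most
$$\sum_{X\in T'}d(X)-\tfrac12C(T')\le(1+\zeta-2\zeta)|T'|\le(1-\theta)|T'|.$$
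It remains to verify the promise.

*Step 3: almost all the weight joins siblings.* Call a part $S_i$ *good* if it belongs to $\mathcal L$, and *bad* otherwise. Let $\mathcal S$ be the set of good parts. The part containing $v_0$ is bad, so $|\mathcal S|\le2s$. By (1), there are at most $1+10\sum_i x(S_i)\le10\theta q$ bad parts, and the sum of their $d$-values is at most $11\theta q$. In particular $\mathcal S\ne\emptyset$. Define:

- $\sigma$, the sum of $w(X,Y)$ over ordered pairs of good siblings;
- $\nu$, the weight of the edges joining two good parts that are not siblings;
- $\beta\le11\theta q$, the weight of the edges joining a good part to a bad part.

Then
$$|\mathcal S|\le\sum_{X\in\mathcal S}d(X)=\sigma+2\nu+\beta. \tag{3}$$

Divide $\mathcal S$ into *classes* according to the parent. An edge *escapes* a class if it has one end in a member of the class and its other end outside their parent.

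Every edge counted by $\nu$ escapes some class. To see this, let it join $X$ and $Y$, with parents $X'\ne Y'$. If its end in $Y$ lies in $X'$, laminarity gives $Y\subsetneq X'$, and so $Y'\subseteq X'$. If also its end in $X$ lies in $Y'$, then $X'\subseteq Y'$, a contradiction.

The weight escaping a class $\mathcal C$ is zero if the parent is $V(H)$. Otherwise it is at most $1.1$, since the parent belongs to $\mathcal L$. It is also at most $|\mathcal C|/4$, by (2) applied to each member and the parent.

Put $y(\mathcal C)=\sum_{X\in\mathcal C}(x(X)+\theta)$, and call $\mathcal C$ *light* if $y(\mathcal C)<1/8$. By (1), $\sum_{\mathcal C}y(\mathcal C)\le2\theta q$, so at most $16\theta q$ classes are not light. Let $m$ be the total number of parts in light classes. The two bounds on escaping weight give
$$\nu\le18\theta q+m/4. \tag{4}$$
By (2), the sum of $w(X,Y)$ over ordered pairs of distinct members of a light class is at most $2|\mathcal C|\,y(\mathcal C)\le|\mathcal C|/4$. Summing $d(X)\ge1$ over the parts in light classes therefore gives
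$$m\le m/4+2\nu+\beta\le3m/4+47\theta q.$$
Thus $m\le188\theta q$. Now (4) gives $\nu\le65\theta q$, and (3) gives $\sigma\ge|\mathcal S|-141\theta q$.

*Step 4: passing to $M$.* For siblings $X,Y$,
$$w(X,Y)-A_{XY}\le w(X,Y)\Big(\frac{x(X)}{d(X)}+\frac{x(Y)}{d(Y)}\Big).$$
Summing and using (1) gives $A(\mathcal S)\ge\sigma-2\theta q$. At most $\theta q/\zeta$ good parts are not cheap, so $(A-C)(\mathcal S)\le2\theta q/\zeta$. Since $M=A-\zeta(A-C)$ and $|\mathcal S|\ge(1-10\theta)q$,
$$M(\mathcal S)\ge|\mathcal S|-145\theta q\ge(1-200\theta)|\mathcal S|=(1-\phi)|\mathcal S|. \qquad ∎$$

Define the procedure $\mathrm{Split}(H,s)$ as follows. Compute a minimum cut of $H$, of weight $\mu$. Run the algorithm of Lemma 5 with the weights divided by $\mu$. Return its split if it finds one, and return the minimum cut (with order 1) otherwise. In the original weights, the price is always at most $\mu$.

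**Corollary 6.** Suppose $H$ has a partition into $q$ parts of weight at most $\rho(q-1)$, where $2\le q\le2s+1$. Then $\mathrm{Split}(H,s)$ has price at most $2\rho/(1+\theta)$.

**Proof.** The boundaries of the parts sum to at most $2\rho(q-1)$, so $\mu\le2\rho$. If $\mu\le2\rho/(1+\theta)$, we are done. Otherwise Lemma 5 applies, and the price is at most $(1-\theta)\mu\le2\rho/(1+\theta)$. ∎

### 3.2 Proof of Proposition 3

Let $\kappa(F)$ be the number of components of $G-F$. It equals $n$ minus the graphic matroid rank of $E\setminus F$. Hence $h_\lambda(F)=w(F)-\lambda\kappa(F)$ is submodular for $\lambda\ge0$.

**Initialization.** We find $\lambda\ge0$ and minimizers $F_0,F_1$ of $h_\lambda$ with $\kappa(F_0)<k\le\kappa(F_1)$.

Start with $F_0=\emptyset$ and $F_1=E$. Both give points on the lower convex hull of $\{(\kappa(F),w(F)):F\subseteq E\}$. Let $\lambda$ be the slope between the two current points, and minimize $h_\lambda$. If $F_0$ is a minimizer, so is $F_1$, and we stop. Otherwise the minimizer gives a hull point whose $\kappa$-value lies strictly between the current two. Replace $F_0$ or $F_1$ by it, preserving $\kappa(F_0)<k\le\kappa(F_1)$. This takes at most $n$ rounds.

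Write $h=h_\lambda$ and $r=k-\kappa(F_0)$. Let $F^*$ be an optimal $k$-cut, so that $\kappa(F^*)=k$. For the analysis, put
$$\Delta=h(F^*)-h(F_0)=\mathrm{OPT}-w(F_0)-\lambda r\ge0,\qquad
\rho=\frac{\mathrm{OPT}+\Delta}{r}\ge\lambda+\frac{2\Delta}{r}.$$

For any edge sets $F,F'$, submodularity gives
$$h(F\cup F')-h(F)\le h(F')-h(F\cap F')\le h(F')-h(F_0).$$
Equivalently,
$$w(F'\setminus F)\le\lambda\big(\kappa(F\cup F')-\kappa(F)\big)+h(F')-h(F_0). \tag{5}$$
This has two consequences.

**(i)** *If $\kappa(F)<k$, some component of $G-F$ has a cut of weight at most $2\lambda$.*

Take $F'=F_1$ in (5) and average over the components of $G-F$. Some component is divided into $q\ge2$ parts at weight at most $\lambda(q-1)$. One of these parts has boundary at most $2\lambda$ within the component.

**(ii)** *If $k-\kappa(F)\ge r/2$, some component of $G-F$ has a partition into $q$ parts of weight at most $\rho(q-1)$, with $2\le q\le r+1$.*

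Take $F'=F^*$. The increase $p=\kappa(F\cup F^*)-\kappa(F)$ is at least $r/2$, so (5) gives $w(F^*\setminus F)\le\lambda p+\Delta\le\rho p$. By averaging, some component is divided into $q\ge2$ parts at weight at most $\rho(q-1)$. If $q>r+1$, merge parts until $r+1$ remain. The weight is then at most $\mathrm{OPT}\le\rho r$.

**The case $r\le4$.** Return $F_0$ together with a minimum-weight split of order $r$ in $G-F_0$. To compute this split, identify one vertex from each component into a single vertex and find a minimum $(r+1)$-cut. The split weighs at most $\mathrm{OPT}$, and at most $2\lambda r$ by (i). It therefore weighs at most the average of these two bounds. The total is at most
$$w(F_0)+\lambda r+\tfrac12\mathrm{OPT}\le\tfrac32\mathrm{OPT}.$$

**The case $r\ge5$.** Put $s=\lceil r/2\rceil\ge3$, so that $r\le2s\le k$. Start with $F=F_0$ and run two phases.

1. While $k-\kappa(F)\ge s$, run $\mathrm{Split}(H,s)$ on every component $H$ of $G-F$ with at least two vertices. Add the split of least price to $F$, trimmed so that $\kappa$ increases by exactly its order.
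2. While $\kappa(F)<k$, add to $F$ the lightest cut of any component of $G-F$.

Exactly $r$ new components are created. By (i), each has price at most $2\lambda$. Phase 1 creates at least $r-s+1\ge r/2$ of them. By (ii) and Corollary 6, each of those also has price at most $2\rho/(1+\theta)$. Hence
$$w(F)\le w(F_0)+\lambda r+\frac{\rho r}{1+\theta}
=\mathrm{OPT}-\Delta+\frac{\mathrm{OPT}+\Delta}{1+\theta}
\le\Big(2-\frac{\theta}{1+\theta}\Big)\mathrm{OPT}. \qquad ∎$$

## 4. Solving the dense set problem

We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm. The matrix $M_U$ is $M$ with all rows and columns outside $U$ set to zero.

Three standard facts are used repeatedly:

- A symmetric nonnegative matrix with row sums at most 1 increases neither $\|\cdot\|_1$ nor $\|\cdot\|$.
- The operator norm is monotone on nonnegative matrices.
- The norm of a symmetric nonnegative matrix is an eigenvalue with a nonnegative eigenvector.

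For a unit vector $y$ we have $y^TMy\le1-\zeta+\zeta\,y^TCy$. Since $\phi=\zeta^2$,
$$y^TMy\ge1-13\phi\quad\Longrightarrow\quad y^TCy\ge1-13\zeta\ge\tfrac12. \tag{6}$$

### 4.1 Witnesses

Call a vector $f\ge0$ a *witness* if
$$\|Cf\|>\gamma\max\{\|f\|,\ \|f\|_1/\sqrt t\}.$$

**Lemma 7.** Given a rational witness, we can find the required set $T$ in polynomial time.

**Proof.** Put $p=16t/\gamma^2$. Keeping only the $p$ largest entries of a vector $z\ge0$ changes it by at most $\|z\|_1/\sqrt p$ in Euclidean norm, because each discarded entry is at most $\|z\|_1/p$.

Apply this truncation to $f$ to get $f'$, and then to $Cf'$ to get $f''$. Then
$$\|f''\|\ge\|Cf\|-2\|f\|_1/\sqrt p\ge\tfrac12\|Cf\|>\tfrac\gamma2\|f'\|.$$
Let $U$ be the union of the supports of $f'$ and $f''$. Then $|U|\le2p$ and $\|C_U\|\ge\gamma/2$.

Let $y\ge0$ be a top unit eigenvector of $C_U$. By Cauchy–Schwarz,
$$\sum_{u,v}C_{uv}\min\{y_u^2,y_v^2\}\ge
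\frac{(y^TCy)^2}{\sum_{u,v}C_{uv}\max\{y_u^2,y_v^2\}}\ge\frac{\gamma^2}8.$$
With $T_z=\{u:y_u^2>z\}$, the left side equals $\int_0^\infty C(T_z)\,dz$, while $\int_0^\infty|T_z|\,dz=1$. So the densest subset $T$ of $U$, which we can compute, has $C(T)/|T|\ge\gamma^2/8$.

If $|T|\le s$, we are done. Otherwise repeatedly delete an index of least weighted degree within $T$ until $s$ indices remain. No deletion decreases $C(T)/(|T|(|T|-1))$. Since $s-1\ge t/3$, the final set satisfies
$$\frac{C(T)}{|T|}\ge\frac{\gamma^2}8\cdot\frac{s-1}{2p}\ge\frac{\gamma^4}{768}\ge4\zeta. \qquad ∎$$

It remains to find a witness.

### 4.2 Walks give a witness or spread out

Put
$$\ell=\Big\lceil\frac{2\ln t}{\ln(1/\gamma)}\Big\rceil+\frac4\zeta,\qquad L=\ell+\frac1\phi.$$
Then $\phi L\le2\Lambda$ and $2^\ell\le t\cdot2^{O(1/\zeta)}$.

**Lemma 8.** In time $2^{O(\ell)}\mathrm{poly}$ we either find a witness or conclude that $M^\ell=K+\bar K$ for nonnegative matrices satisfying
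$$\|Ke_v\|\le\frac2{\sqrt t}\ \text{ for all }v,\qquad
\|\bar K\|\le\tfrac12(1-\zeta/8)^\ell. \tag{7}$$

**Proof.** Put $R=(1-\zeta)(A-C)$, so that $M=C+R$. For each index $v$ and each word $\omega=(\omega_1,\dots,\omega_i)$ of length $i\le\ell$ in the letters $C,R$, test whether
$$f_\omega=\omega_i\cdots\omega_1e_v$$
is a witness. Suppose that none is.

Expand $(C+R)^\ell$. Let $K$ be the sum of the products with at least $\ell/2$ letters $C$, and let $\bar K$ be the sum of the others. Then $0\le\bar K\le(1-\zeta)^{\ell/2}A^\ell$. Since $\zeta\ell\ge4$,
$$\|\bar K\|\le e^{-\zeta\ell/2}\le e^{-1}e^{-\zeta\ell/4}\le\tfrac12(1-\zeta/8)^\ell.$$

Now fix $v$, and call $\omega$ *flat* if $\|f_\omega\|\le\|f_\omega\|_1/\sqrt t$. If $\omega$ is not flat, then $\|Cf_\omega\|\le\gamma\|f_\omega\|$, because $f_\omega$ is not a witness. So the words in $K$ with no flat prefix contribute to $Ke_v$ a vector of norm at most
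$$2^\ell\gamma^{\ell/2}\le\gamma^{\ell/4}\le1/\sqrt t.$$

Group the other words in $K$ by their shortest flat prefix $\omega$. The contribution of one group is entrywise at most $M^{\ell-|\omega|}f_\omega$, so its norm is at most $\|f_\omega\|_1/\sqrt t$. These words $\omega$ form a prefix-free set. Also $\|Cf\|_1+\|Rf\|_1\le\|f\|_1$ for every $f\ge0$. Hence $\sum_\omega\|f_\omega\|_1\le1$, and the groups together contribute norm at most $1/\sqrt t$. ∎

From now on assume (7).

### 4.3 Localization

Put $B=(I+M)/2$ and $\tau=(1-\phi)^{3L}/(16t)$. For every index $v$, compute
$$U_v=\{u:(B^LM^\ell e_v)_u>\tau\}.$$
The vector in this definition has $\ell_1$-norm at most 1. Therefore
$$|U_v|\le1/\tau\le16t\,e^{4\phi L}\le t\,e^{11\Lambda}. \tag{8}$$

**Lemma 9.** If the promise holds, some $U_v$ contains the support of a unit vector $g\ge0$ that has at most $t$ nonzero entries and satisfies $g^TMg\ge1-12\phi$.

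**Proof.** Let $S$ be the promised set, and let $\xi\ge0$ be a top unit eigenvector of $M_S$. Its eigenvalue is at least $1-\phi$, so $\xi^TM^\ell\xi\ge(1-\phi)^\ell$. By (7), $\xi^TK\xi\ge\frac12(1-\phi)^\ell$. Since $\|\xi\|_1\le\sqrt t$, some $v\in S$ has
$$\langle\xi,Ke_v\rangle\ge\frac{(1-\phi)^\ell}{2\sqrt t}.$$

Let $f_0$ be the restriction of $Ke_v$ to $S$. Put $f=(B_S)^Lf_0$ and $m_i=f_0^T(B_S)^if_0$. Then $m_0\le4/t$ by (7), and
$$\|f\|^2=m_{2L}\ge(1-\phi/2)^{2L}\langle\xi,f_0\rangle^2\ge\frac{(1-\phi)^{3L}}{4t}=4\tau.$$
The matrix $B_S$ is positive semidefinite, so the ratios $m_{i+1}/m_i$ are nondecreasing by Cauchy–Schwarz. Using $L\ge1/\phi$, we get
$$\frac{f^TBf}{\|f\|^2}=\frac{m_{2L+1}}{m_{2L}}\ge\Big(\frac{m_{2L}}{m_0}\Big)^{1/(2L)}
\ge(1-\phi)^{3/2}\,4^{-1/L}\ge1-3\phi.$$
Equivalently, $f^T(I-M)f\le6\phi\|f\|^2$.

Set $g_u=\max\{f_u-\tau,0\}$. Since $0\le f\le B^LM^\ell e_v$, the support of $g$ lies in $S\cap U_v$. Also $\|f\|_1\le1$, so
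$$\|g\|^2\ge\|f\|^2-2\tau\|f\|_1\ge\tfrac12\|f\|^2.$$
Finally, replacing $f$ by $g$ increases no term of
$$f^T(I-M)f=\sum_u\Big(1-\sum_{u'}M_{uu'}\Big)f_u^2+\tfrac12\sum_{u,u'}M_{uu'}(f_u-f_{u'})^2.$$
Thus $g^T(I-M)g\le12\phi\|g\|^2$. Normalize $g$. ∎

Both algorithms below try every nonempty set $U=U_v$. We show that they find a witness when $U$ is the set given by Lemma 9.

### 4.4 Proof of Proposition 4(a)

Consider the following semidefinite program over matrices indexed by $U$:
$$\text{maximize }\langle M,X\rangle\quad\text{subject to}\quad
X\succeq0,\quad X\ge0,\quad\operatorname{tr}X=1,\quad\sum_{u,v}X_{uv}\le t.$$
The feasible region is bounded. It has the relative interior point $(I+J/|U|)/(|U|+1)$, where $J$ is the all-ones matrix. The matrix $gg^T$ is feasible, so we can compute a feasible rational $X$ with $\langle M,X\rangle\ge1-13\phi$.

Discard the indices with $X_{uu}=0$. Write $X_{uv}=y_uy_vc_{uv}$, where $y_u=\sqrt{X_{uu}}$ and $c_{uv}=\langle z_u,z_v\rangle\in[0,1]$ for unit vectors $z_u\in\mathbb R^{|U|}$. The vector $y$ is a unit vector. Put $a=11\Lambda$ and
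$$Y_{uv}=y_uy_v\,e^{-a(1-c_{uv})}.$$

**Estimates for $Y$.** Convexity gives $e^{-a(1-c)}\le c+e^{-a}$ for $c\in[0,1]$. Together with (8), this yields
$$\operatorname{tr}Y=1,\qquad\sum_{u,v}Y_{uv}\le t+e^{-a}|U|\le2t. \tag{9}$$

Next, $y^TMy\ge\langle M,X\rangle\ge1-13\phi$, so $y^TCy\ge\frac12$ by (6). Moreover, since $C\le M$,
$$\sum_{u,v}C_{uv}y_uy_v(1-c_{uv})\le y^TMy-\langle M,X\rangle\le13\phi.$$
Jensen's inequality, with weights proportional to $C_{uv}y_uy_v$, now gives $\langle C,Y\rangle\ge\frac12e^{-26a\phi}$. By the hypothesis of (a),
$$26a\phi=286\phi+\frac{286\,\phi^2\ln t}{\ln(1/\gamma)}
\le286\phi+\tfrac{286}{625}\ln(1/\gamma)\le\tfrac12\ln(1/\gamma).$$
Hence
$$\langle C,Y\rangle\ge\tfrac12\sqrt\gamma\ge4\gamma. \tag{10}$$

**Rounding.** Choose an integer $P$ with $100a^2\le P\le200a^2$. Take independent uniform signs $\sigma_{ij}$ for $i\le|U|$ and $j\le P$, and define
$$f_u=y_ue^{-a/2}\prod_{i,j}\Big(1+\sigma_{ij}\sqrt{a/P}\;z_{u,i}\Big)\ \ge0.$$
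Then
$$\mathbb E[f_uf_v]=y_uy_ve^{-a}\prod_i\Big(1+\frac aPz_{u,i}z_{v,i}\Big)^P.$$
We have $|\ln(1+x)-x|\le x^2$ for $|x|\le\frac12$. So the logarithm of the last product differs from $ac_{uv}$ by at most $a^2/P\le0.01$. Thus $\mathbb E[f_uf_v]$ is within a factor $e^{\pm0.01}$ of $Y_{uv}$.

Let
$$Z=f^TCf-\gamma\|f\|^2-\gamma\|f\|_1^2/t.$$
By (9) and (10),
$$\mathbb EZ\ge4\gamma e^{-0.01}-3\gamma e^{0.01}>\gamma/2.$$
Any outcome with $Z>0$ is a witness, because
$$\|f\|\,\|Cf\|\ge f^TCf>\gamma\big(\|f\|^2+\|f\|_1^2/t\big)
\ge\gamma\|f\|\max\{\|f\|,\|f\|_1/\sqrt t\}.$$

**Derandomization.** Approximate the numbers $y_ue^{-a/2}$ and $\sqrt{a/P}\,z_{u,i}$ by rationals. They can be obtained from a rational $LDL^T$ factorization of $X$. Polynomially many bits suffice to keep $f\ge0$ and $\mathbb EZ>0$.

After any of the signs are fixed, the conditional expectation of $f_uf_v$ is still an explicit product with one factor per sign. So the conditional expectations of $Z$ can be computed exactly in polynomial time. Fix the signs one at a time, keeping the conditional expectation positive. This produces a rational witness, and Lemma 7 finishes the proof. ∎

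### 4.5 Proof of Proposition 4(b)

Choose a threshold in $[1-2400\phi,\,1-1200\phi]$ at distance $\Omega(\phi/|U|)$ from every eigenvalue of $M_U$. Let $W$ be the span of the eigenvectors of $M_U$ whose eigenvalues exceed the threshold, and let $D=\dim W$. Because of the gap, standard numerical linear algebra approximates an orthonormal basis of $W$ to any polynomial number of bits in polynomial time.

**The dimension is small.** We have $(M_U)^\ell\le K_U+\bar K_U$. So we can write $(M_U)^\ell=K'+\bar K'$ with $0\le K'\le K_U$ and $0\le\bar K'\le\bar K_U$. Since $2400\phi\le\zeta/8$, (7) shows that every unit vector $y\in W$ satisfies
$$\|K'y\|\ge(1-2400\phi)^\ell-\|\bar K\|\ge\tfrac12(1-2400\phi)^\ell.$$
Sum the squares over an orthonormal basis of $W$, and use (7) and (8):
$$\tfrac14D\,(1-2400\phi)^{2\ell}\le\|K'\|_F^2\le\frac{4|U|}t\le4e^{11\Lambda}.$$
As $\phi\ell\le2\Lambda$, it follows that $D\le e^{O(\Lambda)}$. This bound holds for every $U_v$, whether or not the promise is true.

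**Enumeration.** List $2^{O(D)}$ rational vectors such that every point of the unit ball of $W$ is within $1/40$ of one of them. A grid of spacing $\Theta(D^{-1/2})$ in the computed basis, restricted to the ball of radius 2, suffices. Its size is $2^{O(D)}$ by a volume comparison. For each listed vector $b$, keep its $t$ entries of largest absolute value to get $b'$. Test whether the entrywise absolute value $|b'|$ is a witness.

Let $g$ be the vector from Lemma 9. The matrix $I-M_U$ is positive semidefinite, and its eigenvalues on $W^\perp$ are at least $1200\phi$. Since $g^T(I-M_U)g\le12\phi$, the distance from $g$ to $W$ is at most $1/10$. So some listed $b$ has $\|b-g\|\le1/8$.

The vector $g$ has at most $t$ nonzero entries, so $\|b'-b\|\le\|g-b\|$. As $g\ge0$, the vector $f=|b'|$ therefore satisfies $\|f-g\|\le1/4$. By (6), $\|Cg\|\ge1/2$. Consequently
$$\|Cf\|\ge\tfrac14,\qquad\|f\|_1/\sqrt t\le\|f\|\le\tfrac54.$$
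Thus $f$ is a witness, and Lemma 7 applies. The total time is $2^{O(\ell)}\mathrm{poly}+2^{O(D)}\mathrm{poly}$, as claimed. ∎

This completes the proofs of Theorems 1 and 2.
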